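\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{fullpage}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\St}{St}

\title{Rank one deformations and convexity of the moduli space of Abelian varieties}
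\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we study the tangent directions of rank one in the moduli space $\A_g$ of principally polarized complex Abelian varieties. We build a smooth exhaustion function on $\A_g$ whose Levi form is positive in all these directions.

It follows that the Higgs field of a family of Abelian varieties over a compact curve never has rank one, whereas every other rank occurs. In particular, any Hurwitz family of curves of positive genus with a freely moving simple branch point acquires a nonseparating node.

The same function shows that the cohomological dimension of $\A_g$ for coherent analytic sheaves is $g(g-1)/2$. This is the analytic form of a conjecture of Atyam.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

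For $g\geq 2$, the moduli space $\A_g$ of principally polarized complex Abelian varieties of dimension $g$ is neither compact nor Stein. A classical way to place it between these two extremes is to look at its compact subvarieties. Van der Geer~\cite{vdG} showed that they have codimension at least $g$, and Keel and Sadun~\cite{KS} excluded equality for $g\geq 3$. Their largest dimension was found by Grushevsky, Mondello, Salvati Manni and Tsimerman~\cite{GMST}.

Another way is to compute the cohomological dimension, that is, the largest degree in which a coherent sheaf can have nonzero cohomology. This problem is raised in the survey~\cite{Gr}. Atyam~\cite{At} obtained the upper bound $6$ for $\A_4$ from an affine stratification, and conjectured that the answer is $g(g-1)/2$ in general.

We approach both questions through the tangent directions of $\A_g$. A tangent vector is a symmetric matrix of size $g$, and its rank is well defined. For a family of polarized Abelian varieties over a manifold $S$, the matrix attached to a vector tangent to $S$ is its \emph{Kodaira--Spencer class}, a symmetric map $H^{1,0}\to H^{0,1}$. When $S$ is a curve, we call the rank of this map at a general point the \emph{Higgs rank} of the family. Viehweg and Zuo~\cite{VZ} studied families whose Higgs field is as large as possible. In the other direction, Gonz\'alez-Alonso and Torelli~\cite{GT} showed that every rank from $1$ to $g$ occurs for families of Jacobians over quasi-projective curves. Our first result says what remains when no degeneration is allowed.

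\begin{theorem}\label{th:complete}
Consider a family of polarized Abelian varieties of dimension $g$ over a connected compact complex manifold $S$. Over a dense open subset of $S$, no tangent vector has a Kodaira--Spencer class of rank one.

In particular, the Higgs rank $\rho$ of a family over a compact curve behaves as follows:
\begin{itemize}
\item $\rho=0$ if and only if the family is isotrivial.
\item $\rho=1$ does not occur.
\item Each value $2\leq\rho\leq g$ occurs.
\end{itemize}
\end{theorem}

For a complex space $X$, we denote by $\cd(X)$ the largest $k$ such that $H^k(X,\F)\neq 0$ for some coherent \emph{analytic} sheaf $\F$. We write $\HH_g$ for the Siegel upper half space.

\begin{theorem}\label{th:cd}
Let $\Gamma\subset \Sp(2g,\Q)$ be commensurable with $\Sp(2g,\Z)$. Then
$$
\cd(\Gamma\backslash\HH_g)=\frac{g(g-1)}{2}.
$$
In particular, this is the value of $\cd(\A_g)$.
\end{theorem}

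To our knowledge, the upper bound is new for all $g\geq 5$. We do not prove the corresponding statement for algebraic sheaves; see the appendix.

Both theorems rest on the following two results. We denote by $\LL\varphi$ the Levi form of a function $\varphi$, by $\|\cdot\|$ the Siegel metric, and by $E_h:\HH_g\to\R$ the square of the Hodge norm of a fixed nonzero vector $h\in\R^{2g}$. Normalizations are given in Section~\ref{sec:back}.

\begin{proposition}\label{prop:identity}
For every tangent vector $B$ of rank one, we have
$$\LL E_h(B)=\|B\|\,|\partial E_h(B)|.$$
\end{proposition}

\begin{theorem}\label{th:main}
There exists a smooth $\Sp(2g,\Z)$-invariant function $\Phi:\HH_g\to\R$ such that:
\begin{itemize}
\item the sets $\{\Phi\leq t\}$ have compact images in $\A_g$;
\item $\LL\Phi(B)>0$ for every tangent vector $B$ of rank one.
\end{itemize}
\end{theorem}

The proposition implies that a Hodge norm has no strict local minimum along a curve tangent to rank one directions. This mechanism is close to the one that excludes branch points on least area surfaces in dimension three (Osserman~\cite{Os}). Hass~\cite{Hass} used least area surfaces to find compressing curves for surfaces in Seifert manifolds. General formulas for the derivatives of the Hodge norm were given by Forni~\cite{Fo}.

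Exhaustion functions with a controlled Levi form were used by Mondello~\cite{Mo} to bound the Dolbeault cohomological dimension of the moduli space of curves. The usual difficulty is that a bound on the number of nonpositive eigenvalues is lost when one smooths a maximum of functions (see~\cite{DF}). We avoid it by asking for positivity on a prescribed set of directions, in the spirit of Harvey and Lawson~\cite{HL}. This is a convex condition, and the rank one directions are numerous enough to give the optimal bound.

Finally, we give an application to branched coverings. A branch point of a covering of degree $d$ is \emph{simple} if it has $d-1$ preimages.

\begin{corollary}\label{cor:hurwitz}
Let $f:C\to D$ be a branched covering of connected compact Riemann surfaces, where $C$ has positive genus, and let $y$ be a simple branch point. There is an embedded arc from $y$ to another branch point, with no branch point in its interior, whose preimage contains a nonseparating simple closed curve.
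\end{corollary}

Moving $y$ along this arc degenerates $C$ to a curve with a nonseparating node. When all the branch points are simple, this can be read off the classical normal forms (see Gabai and Kazez~\cite{GK}). Here the other branch points are arbitrary.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background}\label{sec:back}

\subsection{Siegel space and period maps}
The space $\HH_g$ consists of the complex symmetric matrices $\tau$ of size $g$ such that $Y=\im\tau$ is positive definite. Its dimension is $N=g(g+1)/2$. By convention, $\HH_0$ is a point. An element $\gamma\in\Sp(2g,\R)$ with blocks $\left(\begin{smallmatrix}\gamma_1&\gamma_2\\ \gamma_3&\gamma_4\end{smallmatrix}\right)$ acts by
$$
\gamma\tau=(\gamma_1\tau+\gamma_2)J^{-1},\qquad J=\gamma_3\tau+\gamma_4 .
$$
A tangent vector at $\tau$ is a complex symmetric matrix $B$, and the differential of $\gamma$ sends it to $(J^{T})^{-1}BJ^{-1}$. Hence the rank of $B$ is invariant. So is the norm defined by
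$$
\|B\|^2=\operatorname{tr}\big(Y^{-1}BY^{-1}\overline{B}\big).
$$

We write $\Gamma_g=\Sp(2g,\Z)$, so that $\A_g=\Gamma_g\backslash\HH_g$. The congruence subgroup $\Gamma_g(3)$ is torsion free. The quotient $\Gamma_g(3)\backslash\HH_g$ is a quasi-projective manifold carrying a universal family, and the boundary of its Satake compactification has codimension $g$ (see~\cite{BB}).

Consider a family of polarized Abelian varieties over a connected manifold $S$. A symplectic basis of the rational homology of a fiber gives a multivalued holomorphic \emph{period map} to $\HH_g$, whose differential is the Kodaira--Spencer map. Its monodromy preserves a lattice. Hence, after replacing $S$ by a finite unramified covering, we get a holomorphic map $S\to\Gamma_g(3)\backslash\HH_g$.

\begin{example}
The first and last items below follow from Lemma~\ref{lem:rauch}.
\begin{itemize}
\item For a squarefree polynomial $Q$ of degree $2g$, the Jacobians of the curves $w^2=(x-t)Q(x)$ form a family of Higgs rank one. It degenerates at the roots of $Q$.
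\item A Shimura curve of Abelian surfaces with multiplication by a quaternion division algebra is compact, and has Higgs rank two.
\item Following Kodaira~\cite{Ko}, consider double coverings of a fixed curve branched at two moving points that never meet. This gives compact families of arbitrarily large genus with Higgs rank at most two.
\end{itemize}
\end{example}

\subsection{Hodge norms}
We write the elements of $\R^{2g}$ as row vectors $h=(m,n)$ with $m,n\in\R^g$. For $h\neq 0$, we set
$$
E_h(\tau)=(m\tau+n)\,Y^{-1}\,\overline{(m\tau+n)}^{\,T},\qquad u_h=-\log E_h .
$$
For fixed $\tau$, this is a positive definite quadratic form in $h$. Since $(\im\gamma\tau)^{-1}=JY^{-1}\overline J^{\,T}$, we have
\begin{equation}\label{eq:equiv}
E_h(\gamma\tau)=E_{h\gamma}(\tau).
\end{equation}

Let $\mathcal P$ be the set of primitive vectors of $\Z^{2g}$, on which $\Gamma_g$ acts transitively. We define
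$$
s(\tau)=\max_{h\in\mathcal P}u_h(\tau).
$$
Over a compact subset of $\HH_g$, only finitely many $h\in\mathcal P$ can have $u_h$ above a given constant. So $s$ is continuous, and it is $\Gamma_g$-invariant by~\eqref{eq:equiv}.

The sets $\{s\leq t\}$ are compact modulo $\Gamma_g$. This is Mahler's criterion, and it can be seen as follows. In Siegel's fundamental domain, the real part of $\tau$ is bounded, and $Y$ is comparable to its diagonal, whose entries are bounded below (see~\cite[Chapter~I]{Kl}). The diagonal entries of $Y^{-1}$ are values $E_h(\tau)$ with $h\in\mathcal P$, so the condition $s\leq t$ bounds $Y$ from above. In particular, $s$ has a minimum, which we denote by $s_0$.

\subsection{Levi forms}
For a smooth real function $\varphi$ and a tangent vector $B$ at $\tau$, we set
$$
\partial\varphi(B)=\frac{\partial}{\partial z}\varphi(\tau+zB)\Big|_{z=0},\qquad
\LL\varphi(B)=\frac{\partial^2}{\partial z\,\partial\bar z}\varphi(\tau+zB)\Big|_{z=0}.
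$$
Both expressions commute with pullback by holomorphic maps. For a smooth function $\chi:\R\to\R$, we have
\begin{equation}\label{eq:chain}
\LL(\chi\circ\varphi)=\chi'(\varphi)\,\LL\varphi+\chi''(\varphi)\,|\partial\varphi|^2 .
\end{equation}
An \emph{exhaustion} is a continuous real function whose sublevel sets are compact.

\begin{definition}
A smooth function $\varphi$ is \emph{rank one subharmonic} at $\tau$ if $\LL\varphi(B)>0$ for every tangent vector $B$ of rank one at $\tau$.
\end{definition}

Note that the inequality is strict. We will use the regularized maximum $M(t_1,\dots,t_r)$, which is defined for every $r\geq 1$ (see~\cite[Chapter~I, Lemma~5.18]{De}). It has the following properties:
\begin{enumerate}
\item $M$ is smooth, convex, symmetric, and nondecreasing in each variable.
\item $M\geq\max_j t_j$, and the partial derivatives of $M$ have sum $1$.
\item A variable $t_j$ such that $t_j\leq\max_k t_k-2$ can be erased without changing the value of $M$.
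\end{enumerate}
By convexity,
$$\LL\, M(\varphi_1,\dots,\varphi_r)\geq\sum_j \frac{\partial M}{\partial t_j}\,\LL\varphi_j.$$
Hence, if all the $\varphi_j$ are rank one subharmonic at a point, then so is $M(\varphi_1,\dots,\varphi_r)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rank one vectors and reduction to lower dimension}

\subsection{Reduction along a lattice vector}
Let $e_1$ be the first basis vector of $\R^g$, and let $e=(0,e_1)\in\mathcal P$. We have $E_e(\tau)=(Y^{-1})_{11}$. Let $p:\HH_g\to\HH_{g-1}$ be the holomorphic map that erases the first row and the first column.

\begin{lemma}\label{lem:reduction}
If $\gamma\in\Gamma_g$ satisfies $e\gamma=e$, then there is $\gamma'\in\Gamma_{g-1}$ such that $p(\gamma\tau)=\gamma'p(\tau)$ for all $\tau$.
\end{lemma}

\begin{proof}
A point $\tau$ is determined by the subspace $L_\tau=\{(m,n)\in\C^{2g}: m\tau+n=0\}$, and we have $L_{\gamma\tau}=L_\tau\gamma^{-1}$. The symplectic orthogonal of $e$ is $e^\perp=\{m_1=0\}$. Erasing $m_1$ and $n_1$ identifies $e^\perp/\C e$ with $\C^{2g-2}$, and the image of $L_\tau\cap e^\perp$ in this quotient is $L_{p(\tau)}$. We can therefore take for $\gamma'$ the automorphism of $e^\perp/\C e$ induced by $\gamma$.
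\end{proof}

Let $\psi$ be a smooth $\Gamma_{g-1}$-invariant function on $\HH_{g-1}$. For $h\in\mathcal P$, we choose $\gamma\in\Gamma_g$ with $e\gamma=h$, and we set
$$
\psi_h(\tau)=\psi\big(p(\gamma\tau)\big).
$$
By the lemma, this does not depend on the choice of $\gamma$. Let $\Gamma_g$ act on $\HH_g\times\mathcal P$ by $(\tau,h)\mapsto(\gamma\tau,h\gamma^{-1})$. Then both $u_h(\tau)$ and $\psi_h(\tau)$ are invariant functions of the pair $(\tau,h)$.

\subsection{The Levi form of a Hodge norm}
The next lemma contains the only computation of the paper.

\begin{lemma}\label{lem:key}
Let $\gamma\in\Sp(2g,\R)$ and $h=e\gamma$. Let $B$ be a tangent vector of rank one, and let $B'$ be its image under the differential of $p\circ\gamma$. Put
$$a=|\partial u_h(B)|,\qquad b=\|B'\|.$$
Then $B'$ has rank at most one, and
$$
\|B\|=2a+b,\qquad \LL u_h(B)=-a^2-ab .
$$
\end{lemma}

\begin{proof}
By~\eqref{eq:equiv}, we can assume that $\gamma$ is the identity. Consider the maps $\tau\mapsto U\tau U^T+V$, where $U$ is real, invertible and upper triangular, and $V$ is real and symmetric. They act transitively on $\HH_g$. Each of them changes $u_e$ by an additive constant, and changes $p(\tau)$ by an element of $\Sp(2g-2,\R)$. So we can also assume that $B$ is based at $\tau=iI$.

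The imaginary part of $\tau+zB$ is $I+\im(zB)$. The quantity $1/(Y^{-1})_{11}$ is the Schur complement of the lower right block of $Y$. This gives
$$
\frac{1}{E_e(\tau+zB)}=1+\im(zB_{11})-\sum_{j>1}\big(\im(zB_{1j})\big)^2+O(|z|^3).
$$
We take the logarithm, and use that $\partial_z\partial_{\bar z}(\im(zc))^2=|c|^2/2$ for $c\in\C$. We obtain
$$
\partial u_e(B)=\frac{B_{11}}{2i},\qquad
\LL u_e(B)=-\frac14|B_{11}|^2-\frac12\sum_{j>1}|B_{1j}|^2 .
$$

Since $B$ is symmetric of rank one, we can write $B=w^Tw$ for a complex row vector $w=(w_1,w')$. Then $B'=(w')^Tw'$ has rank at most one, and
$$
2a=|w_1|^2,\qquad b=|w'|^2,\qquad \|B\|=|w|^2,\qquad \sum_{j>1}|B_{1j}|^2=|w_1|^2|w'|^2=2ab .
$$
Both formulas follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:identity}]
Every nonzero $h\in\R^{2g}$ is of the form $e\gamma$ with $\gamma\in\Sp(2g,\R)$. Since $E_h=\exp(-u_h)$, Formula~\eqref{eq:chain} and Lemma~\ref{lem:key} give
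$$
\LL E_h(B)=E_h\,(2a^2+ab)=(2a+b)\,aE_h=\|B\|\,|\partial E_h(B)|. \qedhere
$$
\end{proof}

\begin{remark}
Along a holomorphic curve whose tangent vectors have rank at most one, the proposition bounds the Laplacian of $E_h$ by a multiple of its gradient. By Hopf's minimum principle, $E_h$ is constant near any local minimum. So a shortest lattice vector can always be shortened further, unless its length does not vary at all. The next section turns this observation into a strict and global statement.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of the exhaustion function}

In this section, we prove Theorem~\ref{th:main} by induction on $g$. We attach a function to each short lattice vector, and then take a regularized maximum.

\subsection{Convex reparametrization}
We will apply the following standard lemma twice.

\begin{lemma}\label{lem:convex}
Let $F$ be an exhaustion of a topological space $W$. Let $\alpha,\beta:W\to\R$ be continuous, and assume that $\alpha>0$ at every point where $\beta=0$. Then there is a smooth function $\chi:\R\to\R$, with $\chi'\geq 1$ on $[\min F,+\infty)$, such that
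$$
\chi'(F)\,\alpha+\chi''(F)\,\beta^2>0 \quad\text{on } W.
$$
\end{lemma}

\begin{proof}
The open sets $\{\alpha+k\beta^2>0\}$ increase with $k\geq 0$ and cover $W$. So for each integer $n$, one of them, with $k=k_n$, contains the compact set $\{F\leq n\}$. Choose a smooth function $k\geq 0$ on $\R$ such that $k\geq k_n$ on $[n-1,n]$ for all $n\geq\min F$. It suffices to take $\chi'(t)=\exp\int_{\min F}^{t}k$.
\end{proof}

\begin{lemma}\label{lem:psi}
Let $g\geq 1$. If $g\geq 2$, assume that Theorem~\ref{th:main} holds in dimension $g-1$. Then there is a smooth $\Gamma_{g-1}$-invariant function $\psi\geq 0$ on $\HH_{g-1}$ such that
\begin{equation}\label{eq:psi}
\LL\psi(B')>\|B'\|\,|\partial\psi(B')|
\end{equation}
for every tangent vector $B'$ of rank one.
\end{lemma}

\begin{proof}
If $g=1$, there is no such vector and we take $\psi=0$. Otherwise, let $\varphi$ be the function given by Theorem~\ref{th:main} on $\HH_{g-1}$. Let $W$ be the quotient by $\Gamma_{g-1}$ of the space of unit tangent vectors of rank one. We apply Lemma~\ref{lem:convex} with
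$$F=\varphi,\qquad \alpha=\LL\varphi-|\partial\varphi|,\qquad \beta=|\partial\varphi|.$$
By~\eqref{eq:chain}, the function $\psi=\chi\circ\varphi$ satisfies~\eqref{eq:psi} for unit vectors, hence for all vectors of rank one by homogeneity. It is bounded below, so we can add a constant to make it nonnegative.
\end{proof}

We fix such a function $\psi$ for the rest of the section.

\subsection{One function for each short vector}
We define the set of \emph{short pairs} by
$$
\Omega=\big\{(\tau,h)\in\HH_g\times\mathcal P:\ u_h(\tau)\geq s(\tau)-1\big\}.
$$
It is closed and $\Gamma_g$-invariant. Over a compact subset of $\HH_g$, it involves only finitely many vectors $h$. Hence $s$ is an exhaustion of $\Gamma_g\backslash\Omega$. For $t\geq s_0$, we can therefore set
$$
K(t)=\max\big\{\psi_h(\tau):\ (\tau,h)\in\Omega,\ s(\tau)\leq t\big\}.
$$
This is a finite, nonnegative and nondecreasing function of $t$.

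We now choose a smooth function $f:\R\to\R$ such that
\begin{equation}\label{eq:f}
f''>f'>0,\qquad\text{and}\qquad f(t)-f(t-\tfrac12)\geq K(t)+2\quad\text{for } t\geq s_0 .
\end{equation}
For instance, we can take $f'=\exp G$, where $G$ is smooth, $G'>1$, and $\exp G(x)\geq 2K(x+\frac12)+4$ for $x\geq s_0-\frac12$. For $h\in\mathcal P$, we set
$$
F_h=f(u_h)+\psi_h .
$$

\begin{lemma}\label{lem:level}
If $B$ has rank one and $\partial F_h(B)=0$, then $\LL F_h(B)>0$.
\end{lemma}

\begin{proof}
Choose $\gamma\in\Gamma_g$ with $e\gamma=h$, and let $a,b,B'$ be as in Lemma~\ref{lem:key}. We evaluate $f'$ and $f''$ at the value of $u_h$. By~\eqref{eq:chain} and Lemma~\ref{lem:key},
$$
\LL F_h(B)=(f''-f')\,a^2-f'ab+\LL\psi(B').
$$
The hypothesis $\partial F_h(B)=0$ implies $f'a=|\partial\psi(B')|$. Therefore
$$
\LL F_h(B)=(f''-f')\,a^2+\Big(\LL\psi(B')-\|B'\|\,|\partial\psi(B')|\Big).
$$
The first term is positive if $a>0$, by~\eqref{eq:f}, and vanishes otherwise. The second term is positive if $b>0$, by~\eqref{eq:psi}, and vanishes otherwise. Since $2a+b=\|B\|>0$, the sum is positive.
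\end{proof}

The next lemma shows that a vector is negligible well before it stops being short.

\begin{lemma}\label{lem:gap}
Let $(\tau,h)\in\Omega$ with $u_h(\tau)\leq s(\tau)-\frac12$, and let $h_0\in\mathcal P$ satisfy $u_{h_0}(\tau)=s(\tau)$. Then $F_h(\tau)\leq F_{h_0}(\tau)-2$.
\end{lemma}

\begin{proof}
Put $t=s(\tau)$. Using~\eqref{eq:f} and $\psi\geq 0$, we get
$$
F_h(\tau)\leq f(t-\tfrac12)+K(t)\leq f(t)-2\leq F_{h_0}(\tau)-2. \qedhere
$$
\end{proof}

\subsection{Gluing the functions}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $W$ be the quotient by $\Gamma_g$ of the space of triples $(\tau,h,B)$, where $(\tau,h)\in\Omega$ and $B$ is a unit tangent vector of rank one at $\tau$. On $\Omega$ we have $F_h\geq f(s-1)$, and $f$ tends to $+\infty$. So $F_h(\tau)$ defines an exhaustion $F$ of $W$.

By Lemma~\ref{lem:level}, we can apply Lemma~\ref{lem:convex} with $\alpha=\LL F_h(B)$ and $\beta=|\partial F_h(B)|$. We obtain a single function $\chi$ such that, for all $(\tau,h)\in\Omega$, the function $\chi\circ F_h$ is rank one subharmonic at $\tau$. We define
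$$
\Phi(\tau)=M\Big(\chi\big(F_h(\tau)\big):\ (\tau,h)\in\Omega\Big).
$$
There are finitely many arguments and $M$ is symmetric. Hence $\Phi$ is well defined and $\Gamma_g$-invariant.

Let us describe $\Phi$ near a point $\tau_0$. Consider the finite set
$$
\mathcal S=\big\{h\in\mathcal P:\ u_h(\tau_0)>s(\tau_0)-\tfrac34\big\}.
$$
For $\tau$ close enough to $\tau_0$, the following hold:
\begin{itemize}
\item $(\tau,h)\in\Omega$ for all $h\in\mathcal S$.
\item If $(\tau,h)\in\Omega$ and $h\notin\mathcal S$, then $u_h(\tau)<s(\tau)-\frac12$.
\end{itemize}
In particular, any vector $h_0$ realizing $s(\tau)$ belongs to $\mathcal S$. By Lemma~\ref{lem:gap} and the inequality $\chi'\geq 1$, each argument of $M$ with $h\notin\mathcal S$ is at most $\chi(F_{h_0}(\tau))-2$, so it can be erased. Thus, near $\tau_0$,
$$
\Phi=M\big(\chi\circ F_h:\ h\in\mathcal S\big),
$$
where the set $\mathcal S$ is fixed. It follows that $\Phi$ is smooth and rank one subharmonic near $\tau_0$.

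Finally, $\Phi\geq\chi(F_{h_0})\geq \chi(f(s))$ up to an additive constant. So $\Phi$ is an exhaustion of $\A_g$, which completes the induction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Families over a compact base}

\subsection{Compact subvarieties}
In this subsection, $X=\Gamma_g(3)\backslash\HH_g$.

\begin{proposition}\label{prop:subvar}
Let $Z\subset X$ be a compact irreducible analytic subvariety. The smooth points of $Z$ whose tangent space contains a vector of rank one form a proper closed analytic subset of the smooth locus of $Z$.
\end{proposition}

\begin{proof}
The directions of rank one form a closed analytic subset of the projectivized tangent bundle of the smooth locus. Its projection is closed and analytic by the proper mapping theorem. So it is enough to find one smooth point whose tangent space has no vector of rank one.

Embed $X$ in a projective space, and let $\omega$ be the Fubini--Study Hermitian form. By Chow's theorem, $Z$ is algebraic. Choose a homogeneous polynomial $\sigma$ that vanishes on the singular locus of $Z$, but not on all of $Z$. Away from the zeroes of $\sigma$, the function $\log\|\sigma\|^2$ has Levi form $-d\,\omega$ for some constant $d\geq 0$.

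Since $Z$ is compact, there is $c>0$ such that $\LL\Phi(B)\geq c\,\omega(B)$ for all rank one vectors $B$ tangent to $X$ at points of $Z$. Choose $\varepsilon>0$ with $\varepsilon d<c$. The function $\Phi+\varepsilon\log\|\sigma\|^2$ reaches its maximum on $Z$ at a point $x$ where $\sigma\neq 0$. This point is smooth, and the Levi form $\LL\Phi-\varepsilon d\,\omega$ is nonpositive on $T_xZ$. But this form is positive on the vectors of rank one, so $T_xZ$ contains none of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:complete}]
After a finite unramified covering, the family has a period map $P:S\to X$. Its image $Z$ is a compact irreducible subvariety. Let $Z^\circ$ be the set of smooth points of $Z$ whose tangent space has no vector of rank one. By Proposition~\ref{prop:subvar}, the set $P^{-1}(Z^\circ)$ is obtained from $S$ by removing successively two proper closed analytic subsets. So it is open and dense. At each of its points, the image of $dP$ is tangent to $Z$, which proves the first statement.

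Now let $S$ be a curve. We have just seen that $\rho\neq 1$. Also, $\rho=0$ means that $P$ is constant. It remains to realize a given value $2\leq\rho\leq g$.

Choose a tangent vector of rank $\rho$ at a point of $\Gamma_\rho(3)\backslash\HH_\rho$. In the Satake compactification, consider a general complete intersection curve of large degree that passes through this point and is tangent to this vector. It avoids the boundary, whose codimension is $\rho\geq 2$. Over the normalization of its component through the chosen point, the universal family has Higgs rank $\rho$. We conclude by taking the product with a fixed Abelian variety of dimension $g-\rho$.
\end{proof}

\subsection{Moving a simple branch point}
The following lemma is a form of Rauch's variational formula~\cite{Ra}.

\begin{lemma}\label{lem:rauch}
Let $f:C\to D$ be a branched covering, where $C$ has genus $g\geq 1$. Deform $f$ by moving one simple branch point and fixing the other branch points. Then the derivative of the period matrix of $C$ has rank one.
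\end{lemma}

\begin{proof}
Let $x$ be the ramification point above the moving branch point. Choose local coordinates in which $f(z)=z^2$ near $x$. The deformation replaces $z^2$ by $z^2+t$ on a disk around $x$, and does not change the covering outside this disk. Up to sign, its Kodaira--Spencer cocycle is the vector field $\frac{1}{2z}\frac{\partial}{\partial z}$ on a circle around $x$.

Let $\omega_j=\phi_j(z)\,dz$, for $1\leq j\leq g$, be the normalized holomorphic differentials. Up to a nonzero constant, the derivative of $\tau_{jk}$ is the pairing of this cocycle with $\omega_j\omega_k$. This pairing is the residue $\frac12\phi_j(0)\phi_k(0)$. The canonical system has no base point when $g\geq 1$, so the vector $(\phi_j(0))_j$ is nonzero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hurwitz}]
Let $\Sigma$ be the set of branch points other than $y$. The coverings obtained from $f$ by moving $y$ in $D\setminus\Sigma$ are parametrized by a connected finite unramified covering $S^\circ$ of $D\setminus\Sigma$. Let $S$ be its smooth compactification, and let $P:S^\circ\to\A_g$ be the period map. By Lemma~\ref{lem:rauch} and Theorem~\ref{th:main}, the function $\Phi\circ P$ is strictly subharmonic. If it were bounded above, it would extend to a subharmonic function on $S$, and so it would be constant. Hence it is unbounded near some puncture of $S^\circ$, lying above a point $v\in\Sigma$.

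Let $f':C'\to D$ be a covering close to this puncture. Let $\Delta$ be a small disk containing $v$ and the moving branch point $y'$. By the Riemann--Hurwitz formula, all the components of $f'^{-1}(\Delta)$ are disks, with at most one exception, which is an annulus. The exception occurs when the two sheets exchanged around $y'$ belong to the same cycle of the monodromy around $v$.

At the puncture, the curves converge to the admissible covering obtained by pinching the boundary circles of $f'^{-1}(\Delta)$ (see~\cite{HM}). Its dual graph is a tree, unless the annulus exists and is nonseparating. If the dual graph were a tree, then the Jacobians would converge in $\A_g$ (see~\cite{Na}), and $\Phi\circ P$ would be bounded near the puncture. So there is a nonseparating annulus.

This annulus retracts onto a component of the preimage of a segment joining $y'$ to $v$ in $\Delta$. That component therefore contains a nonseparating simple closed curve. Finally, $f'$ is obtained from $f$ by an isotopy of $D$ that fixes $\Sigma$ and carries $y$ to $y'$. Pulling the segment back by this isotopy gives the required arc.
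\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cohomological dimension}

In this section, we put $q=g(g-1)/2$, so that $N-q=g$ and $N+q=g^2$. We first treat the manifold $X=\Gamma\backslash\HH_g$, where $\Gamma$ is a subgroup of finite index in $\Gamma_g(3)$.

\subsection{The lower bound}
This bound comes from topology, by a classical argument (compare with Lee and Szczarba~\cite{LS}). Let $\mathcal T$ be the complex of flags of nonzero isotropic subspaces of $\Q^{2g}$. It has dimension $g-1$. We denote by $\St$ its reduced rational homology in degree $g-1$. By Borel and Serre~\cite[Section~11.4]{BS}, the group $H^{g^2}(\Gamma,\Q)$ is isomorphic to the space of $\Gamma$-coinvariants of $\St$.

\begin{proposition}\label{prop:lower}
We have $\cd(X)\geq q$.
\end{proposition}

\begin{proof}
Send an isotropic subspace $V\subset\Q^{2g}$ to the reduction of $V\cap\Z^{2g}$ modulo $3$. This defines a $\Gamma$-invariant simplicial map from $\mathcal T$ to the analogous complex over the field with three elements, which also has dimension $g-1$. The isotropic coordinate subspaces form a sphere of dimension $g-1$ in $\mathcal T$, on which this map is injective. So the fundamental class of this sphere has a nonzero image, and $\St$ has nonzero coinvariants.

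Since $\HH_g$ is contractible, it follows that $H^{g^2}(X,\C)\neq 0$. The holomorphic de Rham complex gives a spectral sequence from the groups $H^k(X,\Omega_X^j)$ to $H^{j+k}(X,\C)$. Hence $H^k(X,\Omega_X^j)\neq 0$ for some $j,k$ with $j+k=g^2$. Since $j\leq N$, we have $k\geq q$.
\end{proof}

\subsection{The upper bound}
We use the following theorem of Andreotti and Grauert~\cite{AG}. Assume that a complex manifold has a smooth exhaustion whose Levi form has at most $q$ nonpositive eigenvalues at each point. Then the cohomology of every coherent analytic sheaf on this manifold vanishes in all degrees $k>q$. Such a manifold is called \emph{$(q+1)$-complete}.

\begin{proposition}\label{prop:upper}
The manifold $X$ is $(q+1)$-complete. In particular, $\cd(X)\leq q$.
\end{proposition}

\begin{proof}
Since $X\to\A_g$ is finite, $\Phi$ is a smooth exhaustion of $X$. In the projectivized tangent space $\PP^{N-1}$ at a point, the directions of rank one form a Veronese variety of dimension $g-1$. This variety meets every projective subspace of dimension $N-g=q$. So every linear subspace of dimension $q+1$ of the tangent space contains a vector on which $\LL\Phi$ is positive. Hence $\LL\Phi$ has at most $q$ nonpositive eigenvalues.
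\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cd}]
Let $\Gamma$ be commensurable with $\Gamma_g$. Choose a normal subgroup $\Gamma'$ of finite index in $\Gamma$ that is contained in $\Gamma_g(3)$. Let $\pi:X'\to X$ be the corresponding map between the quotients of $\HH_g$. By the two previous propositions, $\cd(X')=q$.

The map $\pi$ is finite. So for every coherent sheaf $\mathcal G$ on $X'$, the sheaf $\pi_*\mathcal G$ is coherent and has the same cohomology as $\mathcal G$. This gives $\cd(X)\geq q$. Conversely, averaging over $\Gamma/\Gamma'$ shows that $\OO_X$ is a direct summand of $\pi_*\OO_{X'}$. Hence every coherent sheaf $\F$ on $X$ is a direct summand of $\pi_*\pi^*\F$, and $\cd(X)\leq q$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{The algebraic setting}

One can ask whether our results have purely algebraic counterparts.

Theorem~\ref{th:complete} is false in characteristic $\ell>2$. Moret-Bailly~\cite{MB} constructed a family of principally polarized Abelian surfaces over $\PP^1$ whose Hodge bundle is $\OO(\ell)\oplus\OO(-1)$. Its Kodaira--Spencer map is a morphism
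$$
\OO(2\ell)\oplus\OO(\ell-1)\oplus\OO(-2)\longrightarrow\Omega^1_{\PP^1}=\OO(-2).
$$
This morphism vanishes on the first two summands, so the Higgs rank is at most one. If the rank were zero, the map to a fine moduli space would factor through Frobenius. The degree $\ell-1$ of the Hodge bundle would then be divisible by $\ell$. So the Higgs rank is exactly one.

For Theorem~\ref{th:cd}, the vanishing of analytic cohomology does not formally imply that of algebraic cohomology. Indeed, there are Stein algebraic surfaces that are not affine (see~\cite[Chapter~VI]{Ha}). To reach algebraic sheaves by the same method, one would need to control the growth of the exhaustion at infinity, and our construction does not do so. The algebraic form of Atyam's conjecture is therefore not settled here.

\end{document}
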